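\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newcommand{\E}{\mathrm{E}}
\newcommand{\N}{\mathrm{N}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\W}{\mathbb{W}}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\Ind}{\mathbf{1}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cN}{\mathcal{N}}

\title{Exact Minimax Risk and Calibrated Bayesian Inference\\ in Monotone Regression}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The rate $n^{-1/3}$ for estimating a monotone regression function is classical, and Bayesian procedures are known to attain it. We pass from rates to exact risks. For normal errors with known variance $\sigma^2$ and every $\LL_p$-loss with $1\le p\le2$, we show that the local asymptotic minimax risk at an arbitrary monotone function $f_0$ is $\kappa_p(\sigma^2/n)^{p/3}\int (f_0')^{p/3}$, where $\kappa_p$ depends only on $p$. We construct one prior whose posterior attains this risk for all $f_0$ and $p$ simultaneously. The prior cuts the function into short pieces and learns their distribution through a Dirichlet process. Exact minimaxity also holds over balls of bounded variation. It follows from a stronger property: at every function, the posterior estimator does asymptotically as well as an oracle who knows the pieces but not their order. The same posterior is calibrated without any smoothness assumption. Its pointwise $(1-\alpha)$-credible intervals cover the truth on a fraction of every subinterval that tends to $1-\alpha$, and its expected loss estimates the actual loss with error $o(n^{-p/3})$.
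\end{abstract}

\section{Introduction}

Consider observations $Y_i=f(X_i)+\varepsilon_i$, $i=1,\ldots,n$, with design points in $[0,1]$ and independent normal errors, where all that is known about $f$ is that it is nondecreasing. Two questions can be asked of any method of inference in this model. How close does it come to the smallest attainable risk, and are its statements of uncertainty correct? In a regular parametric model, the Bernstein--von Mises theorem answers both for Bayesian methods: they are efficient and calibrated. In monotone regression the convergence rate is $n^{-1/3}$, the usual limits are not normal, and even the smallest attainable risk has been known only in order of magnitude.

The frequentist theory centres on the isotonic least squares estimator of Ayer et al.\ \cite{ayer}. Durot \cite{durot} found the limiting behaviour of its $\LL_1$-error at smooth functions, and Zhang \cite{zhang02} obtained nonasymptotic $\LL_p$-risk bounds. Cator \cite{cator} and Chatterjee, Guntuboyina and Sen \cite{cgs} proved local minimax properties, which hold up to constant or logarithmic factors; see Guntuboyina and Sen \cite{gs} for a review. Exact minimax risks are known for ellipsoids (Pinsker \cite{pinsker}) and for Besov bodies (Donoho and Johnstone \cite{dj}), and Zhang \cite{zhang05} attained the latter adaptively by empirical Bayes. These results use a basis in which the least favourable prior has independent coordinates. The monotone class and the balls of bounded variation have no such description, and to our knowledge their exact minimax risks have not been determined.

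On the Bayesian side, Shively, Sager and Walker \cite{ssw} used constrained priors, and Lin and Dunson \cite{ld} projected an unconstrained posterior onto the monotone functions. Chakraborty and Ghosal \cite{cg}, whose work is our starting point, projected a conjugate posterior on step functions. They proved contraction at the rate $n^{-1/3}$ in $\LL_1$, and at this rate up to a logarithmic factor in the empirical $\LL_2$-metric. In \cite{cg2} they found the limiting coverage of the resulting credible intervals at a point where the true function has a positive derivative. This coverage differs from the credibility level, and they proposed a recalibration.

The obstacle to exact results is that a monotone function can look very different from one place to another at the scale $n^{-1/3}$. It may be linear, a regular staircase or an irregular one, and the best estimator and the correct credible interval differ in each case. We let the posterior learn this local structure. The function is cut into windows somewhat longer than $n^{-1/3}$, and its shapes in the windows are treated as a sample from an unknown distribution. We show that the resulting Bayes estimator is as good as an oracle who is told the shapes but not their order. From this we deduce that it is asymptotically minimax, including the constant, locally at every monotone function, over the bounded monotone functions and over every ball of bounded variation. We then show that the same posterior is calibrated, uniformly over such balls. Calibration of intervals is meant in the across-the-function sense of Wahba \cite{wahba} and Nychka \cite{nychka}. Frequentist procedures with lower bounds on this kind of coverage were given by Cai, Low and Ma \cite{clm} and Armstrong, Koles\'ar and Plagborg-M{\o}ller \cite{akp}; here the coverage is asymptotically exact.

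Several ideas come from earlier work. Competing with a rule that knows the empirical distribution of the parameters is the compound decision problem of Robbins \cite{robbins}. Hannan and Robbins \cite{hr} and Greenshtein and Ritov \cite{gr} related this benchmark to the permutation oracle. Datta \cite{datta} proved that hierarchical Bayes rules attain it, and Ignatiadis and Kankanala \cite{ik} obtained rates for Dirichlet process priors. Learning the statistics of short windows of a signal is the principle of universal denoising (Weissman et al.\ \cite{dude}; Sivaramakrishnan and Weissman \cite{sw}). Our prior on fine scales is of the type studied by Johnstone and Silverman \cite{js}. The main new step is a way of permuting the windows of a function that preserves monotonicity, nearly preserves variation, and does not reveal the permutation. It turns the compound benchmark into a lower bound for all estimators.

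Section~\ref{sec:model} describes the model and the prior. Section~\ref{sec:risk} contains the results on risk and Section~\ref{sec:cal} those on calibration. They are proved in Section~\ref{sec:proofs}, with the help of lemmas collected in Section~\ref{sec:aux}.

\section{Model, prior and posterior}\label{sec:model}

We take $X_i=i/n$ and $\varepsilon_i\sim\N(0,1)$; any known variance is reduced to this case by rescaling. The data are denoted by $D_n$. A function is identified with its values at the design points. We write
\[
\|f\|_{p,n}^p=\frac1n\sum_{i=1}^n|f(X_i)|^p,\qquad \|f\|_{\infty,n}=\max_i|f(X_i)|,\qquad \TV(f)=\sum_{i<n}|f(X_{i+1})-f(X_i)|,
\]
and $\|\cdot\|$ for the Euclidean norm. Let $\cF_+$ be the set of nondecreasing functions, $\cF_+(K)=\{f\in\cF_+:|f|\le K\}$ and $\cV(V)=\{f:\TV(f)\le V\}$. The risk of an estimator $\hat f$ and the minimax risk over a class $\mathcal G$ are
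\[
R_p(\hat f,f)=\E_f\|\hat f-f\|_{p,n}^p,\qquad \cR_p(\mathcal G)=\inf_{\hat f}\sup_{f\in\mathcal G}R_p(\hat f,f).
\]
Throughout, $1\le p\le 2$. The letter $C$ denotes absolute constants, and subscripts on $C$ indicate the quantities on which a constant may depend.

The prior has one tuning parameter, an integer $k\ge4$. Let $N$ be the power of two with
\[
n^{2/3}/k\le N<2n^{2/3}/k,\qquad\text{and let}\qquad d=\lceil k^{11/4}\rceil,\quad m=\lfloor n/(dN)\rfloor .
\]
A dyadic interval is a set $\{ah+1,\ldots,(a+1)h\}\subset\{1,\ldots,n\}$, with $a$ an integer and $h$ a power of two. The dyadic intervals of length $N$ are called \emph{bins}. The first $md$ bins are divided into $m$ \emph{windows} of $d$ consecutive bins. The windows are divided into $k$ \emph{groups} of consecutive windows, whose sizes $m_1,\ldots,m_k$ differ by at most one.

Put $\W=\{x\in\mathbb R^d:\sum_jx_j=0\}$. The average of $f$ on the $j$th bin of window $w$ can be written uniquely as
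\[
N^{-1/2}(\lambda_w+\mu_{w,j}),\qquad \lambda_w\in\mathbb R,\quad \mu_w\in\W .
\]
We call $\lambda_w$ the \emph{level} and $\mu_w$ the \emph{profile} of the window. The same operation applied to the data gives $\lambda_w+\zeta_w$ and $y_w=\mu_w+z_w$, where $\zeta_w\sim\N(0,1/d)$, $z_w$ is standard normal on $\W$, and all these variables are independent.

Let $\bar f$ equal the bin averages of $f$ on the windows and vanish elsewhere, and let $r=f-\bar f$. For a dyadic interval $I$ with $|I|\ge2$, the Haar vector $\psi_I$ equals $-|I|^{-1/2}$ on the left half of $I$, $|I|^{-1/2}$ on the right half and zero elsewhere. The remainder $r$ is an orthogonal combination of the $\psi_I$ with $2\le|I|\le N$ and of the indicators of the maximal dyadic intervals of length at most $N$ outside the windows. There are at most $d+\log_2N$ such indicators.

The prior $\Pi$ has the following independent components.
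\begin{enumerate}
\item The levels, and the coefficients of the indicators just mentioned, have flat priors.
\item The coefficient of $\psi_I$ is standard Cauchy with probability $(|I|n^{-2/3})^4$ and zero otherwise.
\item In each group, independently of the other groups, the profiles follow the model
\begin{equation}\label{eq:prior}
\mu_w\mid G\overset{\text{iid}}{\sim}G,\qquad G=\gamma Q+(1-\gamma)G',\qquad \gamma\sim\mathrm{Unif}(0,1),\quad G'\sim\mathrm{DP}(Q).
\end{equation}
Here $\gamma$ and $G'$ are independent, $\mathrm{DP}$ is the Dirichlet process, and $Q$ is the law of a vector in $\W$ whose $d-1$ successive differences are independent standard Cauchy variables.
\end{enumerate}
The posterior is proper, and these components remain independent under it. In particular, the level of window $w$ is a posteriori normal, centred at the observed level, with variance $1/d$.

For the $\LL_p$-loss we use the estimator $\hat f_p=\hat s_p+\hat r$. On each bin of each window, $\hat s_p$ is the number $a$ that minimizes the posterior expectation of $|a-\bar f|^p$, and $\hat s_p=0$ outside the windows. The term $\hat r$ is the posterior mean of $r$. Thus $\hat f_2$ is the posterior mean of $f$, and $\hat f_1$ uses the posterior medians of the bin averages.

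As in \cite{cg}, monotonicity is not built into the prior and may be imposed afterwards by projection. The isotonic regression $\hat f_p^*$ of $\hat f_p$ satisfies $\|\hat f_p^*-f\|_{p,n}\le\|\hat f_p-f\|_{p,n}$ for every $f\in\cF_+$ (Robertson, Wright and Dykstra \cite{rwd}, Theorem~1.6.1). Every risk bound below at a monotone function therefore holds for $\hat f_p^*$ as well.

\section{Exact risk under monotonicity}\label{sec:risk}

\subsection{Preliminaries}

We prove finitely many bounds for fixed $k$, each of the form $\limsup_n a_n(k,V)\le C_Vk^{-c}$ with $c>0$. Choose $n_1<n_2<\cdots$ so that all of them hold in the form $a_n(k,V)\le C_Vk^{-c}+1/l$ whenever $n\ge n_l$, $4\le k\le l$ and $V\in\{1,\ldots,l\}$. Put $\bar k_n=\max\{l:n_l\le n\}$, which tends to infinity and does not depend on $f$, $V$ or $p$.

\medskip
\noindent\textbf{Condition (K)} (Slowly growing resolution). The prior uses $k=k_n$, where $k_n\to\infty$ and $k_n\le\bar k_n$.
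\medskip

\noindent Under this condition, the right side of each of the bounds can be replaced by zero.

For an integer $s\ge1$ and $v\ge0$, let $M_p(s,v)$ be the minimax risk, for the loss $\sum_{j\le s}|a_j-\theta_j|^p$, of estimating $\theta$ from one $\N_s(\theta,I)$ observation when $0\le\theta_1\le\cdots\le\theta_s\le v$. Define
\begin{equation}\label{eq:kappa}
\kappa_p=\sup_{s\ge1,\,v>0}\frac{M_p(s,v)}{s^{1-p/3}v^{p/3}} .
\end{equation}
Lemma~\ref{lem:kappa} shows that $0<\kappa_p<\infty$.

\subsection{Comparison with an oracle}

For a function $f$, let $\cS(f)$ be the set of all $g$ with the following properties:
\begin{enumerate}
\item[(i)] in each group, the profiles of $g$ are a rearrangement of the profiles of $f$;
\item[(ii)] $\|g-f\|_{\infty,n}\le5k^{-1/8}$ and $\TV(g)\le\TV(f)+5k^{-1/8}$;
\item[(iii)] $g\in\cF_+$ if $f\in\cF_+$.
\end{enumerate}
This set contains $f$. An oracle who is told $\cS(f)$ knows the function up to a small uniform error, and knows the exact list of profiles in every group.

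\begin{theorem}\label{th:oracle}
For every $V>0$ and $k\ge4$,
\[
\limsup_{n\to\infty}\ \sup_{1\le p\le2}\ \sup_{f\in\cV(V)}\ n^{p/3}\Big\{\sup_{g\in\cS(f)}R_p(\hat f_p,g)-\cR_p(\cS(f))\Big\}\le C_Vk^{-1/9}.
\]
Under Condition {\rm(K)} the limit is zero.
\end{theorem}

The theorem is a statement about each individual function, which may change with $n$. In particular, an estimator whose risk varies by only $o(n^{-p/3})$ over $\cS(f)$ cannot improve on $\hat f_p$ at $f$ by more than $o(n^{-p/3})$. Insensitivity to the order of the windows thus plays the role that regularity of an estimator plays in parametric efficiency theory.

\subsection{Exact minimax risk under the $\LL_p$-metrics}

For a nondecreasing $f_0:[0,1]\to\mathbb R$, let $f_0'$ be its derivative, which exists almost everywhere, and let $\cN_\delta(f_0)=\{f\in\cF_+:\|f-f_0\|_{\infty,n}\le\delta\}$.

\begin{theorem}\label{th:minimax}
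Assume Condition {\rm(K)} and let $1\le p\le2$.
\begin{enumerate}
\item[\rm(a)] {\rm(Monotone class).} For every $K>0$,
\[
\lim_{n\to\infty} n^{p/3}\cR_p(\cF_+(K))=\lim_{n\to\infty} n^{p/3}\sup_{f\in\cF_+(K)}R_p(\hat f_p,f)=\kappa_p(2K)^{p/3}.
\]
\item[\rm(b)] {\rm(Local asymptotic minimaxity).} For every nondecreasing $f_0$ and every $\delta>0$,
\[
\liminf_{n\to\infty} n^{p/3}\cR_p(\cN_\delta(f_0))\ge\kappa_p\int_0^1f_0'(x)^{p/3}\,dx,
\]
and the bound is attained:
\[
\lim_{\delta\downarrow0}\limsup_{n\to\infty} n^{p/3}\sup_{f\in\cN_\delta(f_0)}R_p(\hat f_p,f)=\kappa_p\int_0^1f_0'(x)^{p/3}\,dx .
\]
\item[\rm(c)] {\rm(Bounded variation).} For every $V>0$, $\ \sup_{f\in\cV(V)}R_p(\hat f_p,f)\big/\cR_p(\cV(V))\to1$.
\item[\rm(d)] {\rm(Smooth functions).} If $f_0$ is continuously differentiable on $[0,1]$, then $R_p(\hat f_p,f_0)=o(n^{-p/3})$.
\end{enumerate}
\end{theorem}

For error variance $\sigma^2$, the constants in (a) and (b) are multiplied by $\sigma^{2p/3}$. Part (b) is a local asymptotic minimax theorem of H\'ajek--Le Cam type at the cube-root rate. It allows $f_0$ to have jumps, flat stretches and a singular component. By (d), efficiency in this sense is compatible with a faster rate at each smooth function. In contrast, the isotonic least squares estimator has squared risk of exact order $n^{-2/3}$ at smooth functions with positive derivative (Chatterjee \cite{chat}).

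The constant $\kappa_p$ is characterized by the finite-dimensional problems in \eqref{eq:kappa}, but we have no closed form for it. For fixed $k$ the prior and the order of the error in Theorem~\ref{th:oracle} are explicit. The sequence $\bar k_n$ is not, and we make no claim about the sample size at which the limits become accurate.

\section{Frequentist calibration of the posterior}\label{sec:cal}

Let $f_0$ be the true function, and let $\E_0$ denote expectation under it. For the unprojected posterior, put
\[
U_i=\Pi\big(f(X_i)\le f_0(X_i)\mid D_n\big),\qquad \varrho_p=\int\|\hat f_p-f\|_{p,n}^p\,d\Pi(f\mid D_n).
\]
The equal-tailed $(1-\alpha)$-credible interval for $f(X_i)$ contains $f_0(X_i)$ exactly when $\alpha/2\le U_i\le1-\alpha/2$. The statistic $\varrho_p$ is the loss that the posterior expects $\hat f_p$ to incur.

\begin{theorem}\label{th:cal}
For every $V>0$ and $k\ge4$, the following assertions hold.
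\begin{enumerate}
\item[\rm(a)] {\rm(Exact coverage).} With the inner supremum taken over all intervals $A\subset[0,1]$ and all $v\in[0,1]$,
\[
\limsup_{n\to\infty}\sup_{f_0\in\cV(V)}\E_0\sup_{A,v}\Big|\frac1n\#\{i:X_i\in A,\ U_i\le v\}-v|A|\Big|\le C_Vk^{-1/17}.
\]
\item[\rm(b)] {\rm(Correct assessment of the loss).}
\[
\limsup_{n\to\infty}\sup_{1\le p\le2}\sup_{f_0\in\cV(V)}n^{p/3}\,\E_0\Big|\|\hat f_p-f_0\|_{p,n}^p-\varrho_p\Big|\le C_Vk^{-1/17}.
\]
\end{enumerate}
Under Condition {\rm(K)} both limits are zero.
\end{theorem}

Assume Condition (K). By (a), on every subinterval and at every level, the fraction of points covered by the credible intervals converges in probability to the credibility. Neither recalibration nor a derivative of $f_0$ is needed. This is not a guarantee at each individual point. By (b) and Markov's inequality, the expected average length of the intervals is $O(n^{-1/3})$.

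Part (b) also gives confidence balls. For any $\eta>0$, the ball $\{f:\|f-\hat f_p\|_{p,n}^p\le\varrho_p+\eta n^{-p/3}\}$ covers $f_0$ with probability tending to one, uniformly over $\cV(V)$. Moreover $\E_0\varrho_p=R_p(\hat f_p,f_0)+o(n^{-p/3})$, so its size obeys the exact bounds of Section~\ref{sec:risk} up to the term $\eta n^{-p/3}$.

\section{Proofs of the main results}\label{sec:proofs}

Let $z$ be standard normal on $\W$ and $\zeta\sim\N(0,1/d)$. For a probability measure $H$ on $\W$, take $\mu\sim H$, with $\mu,z,\zeta$ independent, and put $y=\mu+z$. Write $P_{H,y}$ for the conditional law of $\mu$ given $y$. Define the Bayes risk
\[
B_p(H)=\inf_b\sum_{j=1}^d\E|b_j(y)-\mu_j|^p .
\]
With $H_t$ the empirical distribution of the profiles of $f$ in group $t$, let
\[
\cB_p(f)=n^{-1}N^{1-p/2}\sum_{t=1}^km_tB_p(H_t).
\]
This quantity is constant on $\cS(f)$. We shall convert errors per bin into errors in the risk by means of
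\begin{equation}\label{eq:convert}
n^{-1}N^{1-p/2}md\le N^{-p/2}\le k^{p/2}n^{-p/3}\le kn^{-p/3}.
\end{equation}
Except in the proof of Theorem~\ref{th:minimax}, $k$ is fixed, and $o(1)$ terms are uniform in $p$ and in $f\in\cV(V)$.

\begin{proof}[Proof of Theorem~\ref{th:oracle}]
\emph{Step 1: the lower bound.} We show that
\begin{equation}\label{eq:lower}
\cR_p(\cS(f))\ge\cB_p(f)-\{Ck^{-1/8}\log^2k+o(1)\}n^{-p/3}.
\end{equation}
Put $L=k^{9/8}$ and $\tau=\log L\ge1$. For $u\in[0,L)^2$, give each $x\in\W$ the label
\[
c(x)=\big(\lfloor(x_1+u_1)/L\rfloor,\ \lfloor(x_d+u_2)/L\rfloor\big).
\]
If $u$ is uniformly distributed, then given $z$ the labels of $x$ and $x+z$ differ with probability at most $(|z_1|+|z_d|)/L$. Each $z_j$ is normal with variance less than one. Hence we can fix $u$ so that
\begin{equation}\label{eq:dither}
\sum_{w=1}^m\sum_{j=1}^d\E\big[(\tau+|z_j|)^2\,\Ind\{c(\mu_w+z)\ne c(\mu_w)\}\big]\le Cmd\tau^2/L .
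\end{equation}

Fix $T>0$, and call a window \emph{tame} if the variation of $f$ on it is at most $T/\sqrt N$. At most $V\sqrt N/T\le C_{k,V}m/T$ windows are not tame, and the coordinates of a tame profile lie in $[-T,T]$. A \emph{class} is the set of tame windows in one group whose profiles have a given label. Let $\pi$ permute every class uniformly at random, independently across classes, and fix the other windows.

Let $\tilde f$ be obtained from $f$ by replacing it with its bin averages on the tame windows. Then $\TV(\tilde f)\le\TV(f)$, and $\tilde f$ is nondecreasing if $f$ is. Define
\[
g_\pi=\tilde f+N^{-1/2}\{\mu_{\pi(w),j}-\mu_{w,j}+(2w-1)L\}\quad\text{on bin $j$ of window $w$},
\]
and $g_\pi=f+2mL/\sqrt N$ to the right of the last window.

We claim that $g_\pi\in\cS(f)$ for large $n$. Property (i) is clear. The increments of $g_\pi$ inside window $w$ are those of $\tilde f$ inside window $\pi(w)$. The first and the last coordinates of $\mu_{\pi(w)}-\mu_w$ are at most $L$ in absolute value, because the two profiles have the same label. Hence the increment of $g_\pi$ across the right end of a window exceeds that of $\tilde f$ by an amount in $[0,4L/\sqrt N]$. This proves (iii). Since
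\[
mL/\sqrt N\le nL/(dN^{3/2})\le k^{9/8+3/2-11/4}=k^{-1/8},
\]
it also gives $\TV(g_\pi)\le\TV(f)+4k^{-1/8}$. Finally $\|g_\pi-f\|_{\infty,n}\le2k^{-1/8}+3T/\sqrt N$, so (ii) holds.

The levels and the remainder of $g_\pi$ do not depend on $\pi$. Thus the data depend on $\pi$ only through the vectors $y_w=\mu_{\pi(w)}+z_w$ of the tame windows, and different classes are independent. For a class $\cC$ and $w\in\cC$, let $e_j(\cC)$ be the infimum of $\E|a-\mu_{\pi(w),j}|^p$ over functions $a$ of $(y_{w'}:w'\in\cC)$. By symmetry it does not depend on $w$. Bounding the minimax risk by the Bayes risk, and applying Jensen's inequality on each bin, we get
\begin{equation}\label{eq:bayes}
\cR_p(\cS(f))\ge n^{-1}N^{1-p/2}\sum_{\cC}|\cC|\sum_{j=1}^de_j(\cC).
\end{equation}

It remains to remove the information in the other windows and in the labels. Call an estimator of $\mu_{\pi(w),j}$ \emph{clipped} if it lies in $[y_{w,j}-\tau,y_{w,j}+\tau]$. Its loss is then at most $(\tau+|z_{w,j}|)^2$. Moving an arbitrary estimator to the nearest point of this interval can increase the error only if $|z_{w,j}|>\tau$, and then the new error is at most $2|z_{w,j}|$. So clipping costs at most $C/L$ in risk.

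Call a class \emph{large} if it has at least $\sqrt m$ members. The number of classes is bounded in $n$, so the other classes contain $o(m)$ windows. In a large class, Lemma~\ref{lem:perm} allows us to replace $(y_{w'}:w'\ne w)$ by a copy independent of $(\pi(w),z_w)$, changing the risk of a clipped estimator by $o(1)$. Averaging the estimator over this copy, we obtain a clipped rule $a_{j,\cC}$, a function of one window only, with
\[
\frac1{|\cC|}\sum_{w\in\cC}\E|a_{j,\cC}(\mu_w+z)-\mu_{w,j}|^p\le e_j(\cC)+C/L+o(1).
\]
In group $t$, define $b_j(y)=a_{j,\cC}(y)$ if the group has a large class $\cC$ with label $c(y)$, and $b_j(y)=y_j$ otherwise. This rule is clipped. For a window in a large class, it uses the rule of the correct class unless $c(\mu_w+z)\ne c(\mu_w)$. Since it competes in the infimum defining $B_p(H_t)$, \eqref{eq:dither} gives
\[
\sum_{t=1}^km_tB_p(H_t)\le\sum_{\cC}|\cC|\sum_{j=1}^de_j(\cC)+md\{C\tau^2/L+C_{k,V}/T+o(1)\}.
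\]
Combine this with \eqref{eq:bayes} and \eqref{eq:convert}, and let $n\to\infty$ and then $T\to\infty$. As $k\tau^2/L\le Ck^{-1/8}\log^2k$, we obtain \eqref{eq:lower}.

\medskip
\emph{Step 2: the bin averages.} Let $f$ be the true function. Put $\Lambda=\|\hat s_p-\bar f\|_{p,n}^p$, and let $\Lambda'$ be the posterior expectation of the same loss when $f$ is replaced by a posterior draw. We show that
\begin{equation}\label{eq:coarse}
\E_f\Lambda\le\cB_p(f)+\{Ck^{-3/8}+o(1)\}n^{-p/3},\qquad \E_f|\Lambda-\Lambda'|=o(n^{-p/3}).
\end{equation}
It suffices to verify this along arbitrary sequences $f_n\in\cV(V)$ and $p_n\in[1,2]$, passing to subsequences when needed. We have $\sum_w\|\mu_w\|\le\sqrt{dN}\,V\le C_{k,V}m$, so the measures $H_t$ are tight. We may therefore assume that $p_n\to p$ and that every $H_t$ converges weakly. Fix a group, and let $H$ be the limit.

The function $\rho_p(a)=\E|a+\zeta|^p$ is strictly convex and satisfies $\rho_p(a)\ge|a|^p$. For a law $P$ on $\W$ with finite second moment, let $b_{p,j}(P)$ be the unique minimizer of $b\mapsto\int\rho_p(b-x_j)\,dP(x)$. Minimizers of convex functions are stable under pointwise convergence. Hence $b_{p,j}(P)$ is continuous in $(p,P)$ when $P$ carries the Wasserstein metric $W_2$.

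Let $\Pi_w$ be the posterior law of the profile of window $w$. On bin $j$ of this window,
\[
\sqrt N\hat s_p=\lambda_w+\zeta_w+b_{p,j}(\Pi_w).
\]
Consequently, $\Lambda$ and $\Lambda'$ are $n^{-1}N^{1-p/2}$ times the sums over windows of
\[
F=\sum_j|\zeta+b_{p,j}(P)-\mu_j|^p\qquad\text{and}\qquad F'=\sum_j\int\rho_p(b_{p,j}(P)-x_j)\,dP(x),
\]
evaluated at $(\mu,z,\zeta,P)=(\mu_w,z_w,\zeta_w,\Pi_w)$. Comparing $b_{p,j}(P)$ with $y_j=\mu_j+z_j$ shows that $F'\le C_d(1+\int\|x-y\|^2dP)$. The same bound then holds for $|b_{p,j}(P)-y_j|^p$. So both $F$ and $F'$ satisfy the growth condition of Lemma~\ref{lem:compound}. By that lemma, their averages over the group converge in mean to the same number,
\[
B_p'(H)=\inf_b\sum_j\E\rho_p(b_j(y)-\mu_j).
\]
This proves the second assertion in \eqref{eq:coarse}.

The map $(H,y)\mapsto P_{H,y}$ is continuous (see the proof of Lemma~\ref{lem:compound}), so Fatou's lemma gives $B_p'(H)\le\liminf B'_{p_n}(H_t)$. In $B_p$, the optimal rule has risk at most $\E|z_j|^p\le1$ in each coordinate. Minkowski's inequality therefore gives $B_p'\le B_p+Cd\cdot d^{-1/2}$. Since $kd^{-1/2}\le k^{-3/8}$, the first assertion follows from \eqref{eq:convert}.

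\medskip
\emph{Step 3: conclusion.} We have $\cS(f)\subset\cV(V+5)$. By \eqref{eq:lower} and the last statement of Lemma~\ref{lem:fine}, $n^{p/3}\cB_p(f)\le C_V+o(1)$, and hence
\begin{equation}\label{eq:bounded}
n^{p/3}\E_f\Lambda\le C_V+o(1).
\end{equation}
By Lemma~\ref{lem:fine} and Jensen's inequality,
\[
(\E_f\|\hat r-r\|_{p,n}^p)^{1/p}\le\{C_Vk^{-1/4}(\log k)^{1/2}+o(1)\}n^{-1/3}.
\]
For any vectors $a$ and $b$,
\begin{equation}\label{eq:perturb}
\big|\|a+b\|_{p,n}^p-\|a\|_{p,n}^p\big|\le2\|b\|_{p,n}(\|a\|_{p,n}+\|b\|_{p,n})^{p-1}.
\end{equation}
Take $a=\hat s_p-\bar f$ and $b=\hat r-r$, and use H\"older's inequality, \eqref{eq:coarse} and \eqref{eq:bounded}. This yields
\begin{equation}\label{eq:upper}
R_p(\hat f_p,f)\le\cB_p(f)+\{C_Vk^{-1/9}+o(1)\}n^{-p/3}.
\end{equation}
Apply \eqref{eq:upper}, with $V+5$ in place of $V$, to each $g\in\cS(f)$. Since $\cB_p(g)=\cB_p(f)$, comparison with \eqref{eq:lower} proves the theorem.
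\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:minimax}]
Put $\epsilon_n=5k_n^{-1/8}\to0$. By Theorem~\ref{th:oracle}, uniformly over $f\in\cV(V)$,
\begin{equation}\label{eq:use}
R_p(\hat f_p,f)\le\cR_p(\cS(f))+o(n^{-p/3}).
\end{equation}

(a) We have $\cR_p(\cF_+(K))=M_p(n,2K)/n$, so Lemma~\ref{lem:kappa} gives the first limit. If $f\in\cF_+(K)$, then $\cS(f)\subset\cF_+(K+\epsilon_n)$. By \eqref{eq:kappa}, the minimax risk of this class is at most $\kappa_p\{(2K+2\epsilon_n)/n\}^{p/3}$. Now use \eqref{eq:use}.

(b) Divide $(0,1]$ into $q$ intervals $A_l=((l-1)/q,l/q]$. Let $\nu_l\sim n/q$ be the number of design points in $A_l$, and put $\Delta_l=f_0(l/q)-f_0((l-1)/q)$ and $V=f_0(1)-f_0(0)$. The step function equal to $q\Delta_l$ on $A_l$ has integral $V$ and converges to $f_0'$ almost everywhere. As $p/3<1$, its power $p/3$ is uniformly integrable. Therefore
\begin{equation}\label{eq:riemann}
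q^{-1}\sum_{l=1}^q(q\Delta_l)^{p/3}\to\int_0^1(f_0')^{p/3}\qquad(q\to\infty).
\end{equation}

On each $A_l$ with $\Delta_l\le\delta$, let $f$ be any nondecreasing function with values between $f_0((l-1)/q)$ and $f_0(l/q)$. On the other intervals let $f=f_0$. All these functions belong to $\cN_\delta(f_0)$. A product of least favourable priors gives
\[
\cR_p(\cN_\delta(f_0))\ge n^{-1}\sum_{l:\Delta_l\le\delta}M_p(\nu_l,\Delta_l).
\]
By Lemma~\ref{lem:kappa}, $n^{p/3}$ times the right side converges to $\kappa_pq^{-1}\sum_{l:\Delta_l\le\delta}(q\Delta_l)^{p/3}$. At most $V/\delta$ terms of \eqref{eq:riemann} are missing, and each is at most $q^{p/3-1}V^{p/3}$. Letting $q\to\infty$ proves the lower bound.

If $f\in\cN_\delta(f_0)$, then $\cS(f)\subset\cN_{2\delta}(f_0)$ for large $n$. On $A_l$, the members of the latter set take values in a known interval of length $\Delta_l+4\delta$. Estimating separately on each $A_l$ and using \eqref{eq:kappa} and \eqref{eq:use}, we get
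\[
\limsup_n n^{p/3}\sup_{f\in\cN_\delta(f_0)}R_p(\hat f_p,f)\le\kappa_pq^{-1}\sum_l\{q(\Delta_l+4\delta)\}^{p/3}.
\]
Let $\delta\downarrow0$ and then $q\to\infty$.

(c) For $a\ge1$ we have $\cR_p(\cV(aV))\le a^p\cR_p(\cV(V))$. Indeed, one can divide the data by $a$, add independent noise to restore unit variance, apply an estimator for $\cV(V)$ and multiply the result by $a$. By convexity of the loss, the randomization can be averaged out. Since $\cS(f)\subset\cV(V+\epsilon_n)$ for $f\in\cV(V)$, \eqref{eq:use} bounds the maximal risk of $\hat f_p$ by $(1+\epsilon_n/V)^p\cR_p(\cV(V))+o(n^{-p/3})$. The last term is negligible by (a), because $\cV(V)\supset\cF_+(V/2)$.

(d) Fix an integer $a\ge1$. For large $n$, split each window into runs of between $ak$ and $2ak$ bins, and estimate the profile by fitting a straight line to $y$ on each run. The average variance per bin is at most $2/(ak)$. A run spans an interval of length at most $4an^{-1/3}$, on which $f_0$ is uniformly within $o(n^{-1/3})$ of a linear function. The average squared bias is therefore $N\cdot o(n^{-2/3})=o(1/k)$. By Jensen's inequality and \eqref{eq:convert}, $n^{p/3}\cB_p(f_0)\le\{2/a+o(1)\}^{p/2}$. Apply \eqref{eq:upper} under Condition (K), and let $a\to\infty$.
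\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:cal}]
(a) Let $\mu_w$ and $r_0$ be the profiles and the remainder of $f_0$, and let $\Phi$ be the standard normal distribution function. On bin $j$ of window $w$, the posterior probability that $\bar f\le\bar f_0$ is $u_{w,j}=u_j(\mu_w,\zeta_w,\Pi_w)$, where
\[
u_j(\mu,\zeta,P)=\int\Phi\big(\sqrt d\,(\mu_j-\zeta-x_j)\big)\,dP(x).
\]
This function is bounded and continuous. When $\mu\sim H$, the variable $u_j(\mu,\zeta,P_{H,y})$ is the conditional distribution function of $\mu_j-\zeta$ given $y$, evaluated at $\mu_j-\zeta$. That distribution function is continuous, so the variable is uniform on $(0,1)$, whatever $H$ is.

Pass to subsequences as in Step 2, and apply Lemma~\ref{lem:compound} to continuous functions of $u_j$. It follows that, in each group, the empirical distribution function of the $u_{w,j}$ converges to the uniform one, uniformly and in mean. The design points in any interval $A$ differ from a union of whole groups by at most $\{2/k+o(1)\}n$ points. Thus the assertion holds with $u_{w,j}$ in place of $U_i$ and with the bound $C/k$. The $o(n)$ points outside the windows can be ignored.

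For $i$ in bin $j$ of window $w$, the Lipschitz property of $\Phi$ gives
\[
|U_i-u_{w,j}|\le\sqrt{dN}\int|r(X_i)-r_0(X_i)|\,d\Pi(f\mid D_n).
\]
By Lemma~\ref{lem:fine}, the average over $i$ of the right side has expectation at most
\[
C_Vk^{11/8-1/2-1}\log k+o(1)=C_Vk^{-1/8}\log k+o(1).
\]
So the expected fraction of points with $|U_i-u_{w,j}|>k^{-1/16}$ is at most $C_Vk^{-1/16}\log k+o(1)$. At the remaining points, replacing $u_{w,j}$ by $U_i$ amounts to changing $v$ by at most $k^{-1/16}$. This proves (a).

(b) We use \eqref{eq:perturb} twice. First, as in Step 3, it bounds $\E_0|\,\|\hat f_p-f_0\|_{p,n}^p-\Lambda|$ by $\{C_Vk^{-1/9}+o(1)\}n^{-p/3}$. Second, applied to a posterior draw, it gives the same bound for $\E_0|\varrho_p-\Lambda'|$. Here we use that $\E_0\Lambda'$ obeys \eqref{eq:bounded}, by \eqref{eq:coarse}, and that
\[
\int\|\hat r-r\|_{2,n}^2\,d\Pi(f\mid D_n)\le\int\|r-r_0\|_{2,n}^2\,d\Pi(f\mid D_n).
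\]
The second part of \eqref{eq:coarse} completes the proof.
\end{proof}

\section{Auxiliary results}\label{sec:aux}

Let $\varphi$ be the standard normal density on a Euclidean space. For a measure $G$ of mass at most one, put
\[
q_G(y)=\int\varphi(y-x)\,dG(x),\qquad \ell_G(y)=\log\{\varphi(0)/q_G(y)\}\in[0,\infty].
\]
If $G$ is a probability measure, then $\int e^{\|x-y\|^2/2}\,dP_{G,y}(x)=e^{\ell_G(y)}$. Jensen's inequality gives
\begin{equation}\label{eq:jensen}
\int\|x-y\|^2\,dP_{G,y}(x)\le2\ell_G(y).
\end{equation}

\begin{lemma}\label{lem:compound}
Fix $d$. Along a sequence $s\to\infty$, let $\mu_1,\ldots,\mu_s\in\W$ be vectors, possibly depending on $s$, such that $s^{-1}\sum_w\|\mu_w\|$ is bounded and their empirical distribution converges weakly to $H$. Let $y_w=\mu_w+z_w$, with $z_w$ and $\zeta_w$ as in Section~\ref{sec:model}. Let $\Pi_w$ be the posterior law of the $w$th profile given $y_1,\ldots,y_s$ under the prior \eqref{eq:prior}. Let $F(p,\mu,z,\zeta,P)$ be continuous, with the metric $W_2$ on $P$, and bounded in absolute value by a constant times
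\[
1+\|z\|^2+\zeta^2+\int\|x-\mu-z\|^2\,dP(x).
\]
If $p_s\to p$, then, with $\mu\sim H$ and $y=\mu+z$,
\[
\frac1s\sum_{w=1}^sF(p_s,\mu_w,z_w,\zeta_w,\Pi_w)\to\E F(p,\mu,z,\zeta,P_{H,y})\qquad\text{in mean}.
\]
\end{lemma}

\begin{proof}
The measures of mass at most one on $\W$ form a compact metrizable space under vague convergence. If $h$ is continuous with at most quadratic growth, then $\int h(x)\varphi(y-x)\,dG(x)$ is jointly continuous in $(G,y)$. Hence $\ell_G(y)$ is jointly continuous with values in $[0,\infty]$, and $P_{G,y}$ is jointly $W_2$-continuous at every $G\ne0$.

Let $G$ be a draw from the posterior, and let $w$ be an independent uniform index. By Chebyshev's inequality, the empirical law of the triples $(\mu_w,z_w,\zeta_w)$ converges weakly, in probability, to the law of $(\mu,z,\zeta)$. This limit is nonrandom. So every subsequence has a further subsequence along which $(G,y_w)$ converges in law to a pair $(G_\infty,y)$ with independent components.

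We first show that
\begin{equation}\label{eq:entropy}
\limsup_s\E\,\ell_G(y_w)\le\E\,\ell_H(y)<\infty .
\end{equation}
The Cauchy tails of $Q$ give $\ell_Q(x)\le C_d+2d\log(1+\|x\|)$. Since $\E\|y_w\|$ is bounded, $\ell_Q(y_w)$ is uniformly integrable. Also $\E\,\ell_H(y)\le\E\,\ell_Q(y)<\infty$, because $y$ has density $q_H$ and Kullback--Leibler divergences are nonnegative.

For $0<a<1/4$ and $R>0$, consider the event
\[
\mathcal U=\{a\le\gamma\le2a,\ \ q_{G'}(x)>(1-a)q_H(x)\text{ for all }\|x\|\le R\}.
\]
Its second condition defines a weak neighbourhood of $H$. The Dirichlet process has full weak support when its base measure has full support (Ghosal and van der Vaart \cite{gv}, Chapter~4), so $\Pi(\mathcal U)>0$. The posterior density of $G$ with respect to the prior is proportional to $\exp\{-\sum_w\ell_G(y_w)\}$. Its divergence from the prior is nonnegative, and therefore
\[
\E\Big[\sum_{w=1}^s\ell_G(y_w)\,\Big|\,y_1,\ldots,y_s\Big]\le-\log\int e^{-\sum_w\ell_G(y_w)}\,d\Pi\le-\log\Pi(\mathcal U)+\sup_{\mathcal U}\sum_{w=1}^s\ell_G(y_w).
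\]
On $\mathcal U$, we have $\ell_G(x)\le\ell_H(x)-\log(1-3a)$ for $\|x\|\le R$, and $\ell_G(x)\le\ell_Q(x)+\log(1/a)$ for all $x$. Divide by $s$ and take expectations. Letting $s\to\infty$, then $R\to\infty$, and then $a\downarrow0$ gives \eqref{eq:entropy}.

By Fatou's lemma and \eqref{eq:entropy}, $\E\,\ell_{G_\infty}(y)\le\E\,\ell_H(y)$. On the other hand, for a fixed measure $G_1$ of mass at most one, $\E\,\ell_{G_1}(y)\ge\E\,\ell_H(y)$. Equality holds only if $q_{G_1}=q_H$, which by Fourier transformation means $G_1=H$. Independence now forces $G_\infty=H$ almost surely. Thus $G\to H$ in probability. The nonnegative variables $\ell_G(y_w)$ converge to $\ell_H(y)$ in law and their means converge, so they are uniformly integrable.

We have $\Pi_w=\E[P_{G,y_w}\mid w,y_1,\ldots,y_s]$. By \eqref{eq:jensen}, the variables $\int\|x-y_w\|^2\,d\Pi_w(x)$ are uniformly integrable as well. The quantity $W_2^2(P_{G,y_w},P_{H,y_w})$ tends to zero in probability, and by \eqref{eq:jensen} it is at most $4\ell_G(y_w)+4\ell_H(y_w)$. It therefore tends to zero in mean on each event $\{\|y_w\|\le R\}$. Convexity of $W_2^2$ and tightness of $y_w$ give
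\[
W_2(\Pi_w,P_{H,y_w})\to0\qquad\text{in probability}.
\]

By uniform integrability, it suffices to prove the lemma for bounded $F$. By tightness and continuity, we may then replace $(p_s,\Pi_w)$ by $(p,P_{H,y_w})$, at a cost that tends to zero in mean. What remains is the empirical average of a bounded continuous function of $(\mu_w,z_w,\zeta_w)$, and this converges to the stated limit.
\end{proof}

\begin{lemma}\label{lem:perm}
Let $a_1,\ldots,a_s\in\W$ have norms at most $T'$, let $\pi$ be a uniform random permutation of $\{1,\ldots,s\}$, and put $y_w=a_{\pi(w)}+z_w$. For fixed $d$ and $T'$, the total variation distance between the joint law of $\pi(1)$ and $(y_2,\ldots,y_s)$ and the product of their laws tends to zero as $s\to\infty$, uniformly in the $a_w$.
\end{lemma}

\begin{proof}
By relabelling, it is enough to compare the conditional laws of $(y_2,\ldots,y_s)$ given $\pi(1)=1$ and given $\pi(1)=2$. In both cases this vector lists, in uniformly random order, one draw from each $\N(a_w,I)$ with $w\ge3$ and one extra draw. The extra draw comes from $\N(a_2,I)$ in the first case and from $\N(a_1,I)$ in the second.

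Let $\nu_i$ be $\N(a_i,I)$ conditioned on the ball of radius $R$ about the origin, for $i=1,2$. Taking the extra draw from $\nu_2$ or $\nu_1$ instead makes an error that tends to zero as $R\to\infty$, uniformly in $s$. There is $\eta=\eta(d,T',R)>0$ such that $\N(a_w,I)\ge\eta(\nu_1+\nu_2)$ for every $w$. So each of the $s-2$ common draws can be taken from $\nu_1$ with probability $\eta$, from $\nu_2$ with probability $\eta$, and from a residual law otherwise.

Condition on which draws are residual and on their values, and let $t\sim\mathrm{Bin}(s-2,2\eta)$ be the number of the other common draws. Counting the extra draw, there are $t+1$ draws from $\nu_1$ and $\nu_2$. The number taken from $\nu_1$ is $\mathrm{Bin}(t,1/2)$ in the first case and $1+\mathrm{Bin}(t,1/2)$ in the second. These laws differ by at most $C(t+1)^{-1/2}$ in total variation, and $t\to\infty$ in probability. Let $s\to\infty$ and then $R\to\infty$.
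\end{proof}

\begin{lemma}\label{lem:fine}
For fixed $k\ge4$, uniformly over $f_0\in\cV(V)$ with remainder $r_0$,
\begin{align*}
\E_0\int\|r-r_0\|_{2,n}^2\,d\Pi(f\mid D_n)&\le\{C_Vk^{-1/2}\log k+o(1)\}n^{-2/3},\\
\E_0\int\|r-r_0\|_{1,n}\,d\Pi(f\mid D_n)&\le\{C_Vk^{-1}\log k+o(1)\}n^{-1/3}.
\end{align*}
Moreover, $\cR_p(\cV(V))\le\{C_V+o(1)\}n^{-p/3}$ uniformly in $1\le p\le2$.
\end{lemma}

\begin{proof}
Let $y\sim\N(\theta,1)$, and let $G$ be standard Cauchy with probability $\omega\le1/2$ and zero otherwise. We claim that, for $l=1,2$,
\begin{equation}\label{eq:scalar}
\E\int|x-\theta|^l\,dP_{G,y}(x)\le C\{\omega^{1/2}+|\theta|\log(1/\omega)\}.
\end{equation}
The Cauchy component gives $\ell_G(y)\le C+\log(1/\omega)+\log(1+y^2)$. For $|\theta|\ge1$, the claim follows from this and \eqref{eq:jensen}.

For $|\theta|<1$, use $|x-\theta|^l\le2|\theta|+2|x|^l$, and put $t=\frac12\log(1/\omega)$. Since $|x|^l/(1+x^2)$ is bounded and $q_G\ge\varphi/2$, we have $\int|x|^l\,dP_{G,y}\le C\omega/\varphi(y)$. The contribution of $|y|\le t$ to the expectation is thus at most $C\omega\int_{-t}^te^{|y|}\,dy\le C\omega^{1/2}$. For $|y|>t$, \eqref{eq:jensen} gives $\int|x|^l\,dP_{G,y}\le C(1+y^2)$, which contributes at most $Ce^{-t}=C\omega^{1/2}$. This proves \eqref{eq:scalar}.

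Now consider the at most $n/h$ dyadic intervals of length $h\le N$. Put $\xi=hn^{-2/3}<2/k$, so that $\omega=\xi^4$. The absolute values of the corresponding Haar coefficients of $f_0$ sum to at most $V\sqrt h/2$. Summing \eqref{eq:scalar} over these intervals gives at most
\[
C\{n\xi^2/h+V\sqrt h\log(1/\xi)\}=Cn^{1/3}\{\xi+V\xi^{1/2}\log(1/\xi)\}.
\]
For the first bound, divide by $n$ and sum over the dyadic values of $h$. For the second, multiply also by $\sum_i|\psi_I(i)|=\sqrt h=n^{1/3}\xi^{1/2}$ before summing. The components with flat priors contribute at most $2(d+\log_2N)/n$ and $\sqrt{2N}(d+\log_2N)/n$ respectively, and both are negligible.

For the last statement take $k=4$, and estimate $\bar f$ by the bin averages of the data and $r$ by $\hat r$. The squared risk is at most $1/N+\{C_V+o(1)\}n^{-2/3}$. Finally, $R_p\le R_2^{p/2}$.
\end{proof}

\begin{lemma}\label{lem:kappa}
We have $0<\kappa_p<\infty$, and $M_p(n,V)\sim\kappa_pn^{1-p/3}V^{p/3}$ as $n\to\infty$ for every fixed $V>0$.
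\end{lemma}

\begin{proof}
The parameter set in the definition of $M_p(s,v)$ is compact, and estimators may be restricted to $[0,v]^s$. By the minimax theorem, $M_p(s,v)$ is the largest Bayes risk over priors on this set. Placing two independent priors side by side, with the second shifted upwards, gives
\[
M_p(s+s',v+v')\ge M_p(s,v)+M_p(s',v').
\]
In particular, $M_p$ is nondecreasing in both arguments. Repeating each coordinate $h$ times and dividing it by $\sqrt h$ gives, by sufficiency,
\[
M_p(hs,v/\sqrt h)\ge h^{1-p/2}M_p(s,v).
\]

Fix $s$, $v$ and $0<\eta<1$. Put $t=\lfloor(1-\eta)\{nV^2/(sv^2)\}^{1/3}\rfloor$ and $h=\lfloor n/(ts)\rfloor$. For large $n$ we have $ths\le n$ and $tv/\sqrt h\le V$. Hence
\[
M_p(n,V)\ge th^{1-p/2}M_p(s,v)\sim(1-\eta)^{p/2}\,n^{1-p/3}V^{p/3}\,\frac{M_p(s,v)}{s^{1-p/3}v^{p/3}}.
\]
It follows that $\liminf_nM_p(n,V)/(n^{1-p/3}V^{p/3})\ge\kappa_p$. The ratio never exceeds $\kappa_p$, by definition, so it converges to $\kappa_p$. The limit is finite because $M_p(n,V)\le n\cR_p(\cV(V))$ and Lemma~\ref{lem:fine} applies. It is positive because $M_p(1,1)>0$.
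\end{proof}

\end{document}
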